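# Eisenstein–Kronecker cocycles and the Birch and Swinnerton-Dyer formula for CM elliptic curves over arbitrary number fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the full Birch and Swinnerton-Dyer conjecture for every elliptic curve with complex multiplication, over any number field, whose $L$-function does not vanish at $s=1$. We also show that this nonvanishing is equivalent to the finiteness of a single $p^\infty$-Selmer group. Both results follow from a main conjecture for the Eisenstein–Kronecker cocycle of an arbitrary extension of an imaginary quadratic field, which we prove at split, inert and ramified primes.

## 1. Introduction

Let $K$ be an imaginary quadratic field and $F/K$ a finite extension. The critical values of the Hecke $L$-functions of $F$ are periods of a cohomology class built from Eisenstein–Kronecker series. This idea goes back to Colmez [Co2] and Sczech [Sc], and was developed by Bergeron, Charollois and García [BCG] and by Kings and Sprang [KS1]. It gives the integrality of these values and their interpolation by $p$-adic measures when $p$ splits in $K$; see Colmez–Schneps [CS], [KS1] and Flórez [Fl]. For unramified non-ordinary primes, Kings and Sprang [KS2] recently obtained locally analytic distributions.

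The question behind this work is what these integers count. For the Hecke character of an elliptic curve $E/F$ with complex multiplication, the conjecture of Birch and Swinnerton-Dyer gives the answer. The theorems of Coates–Wiles [CW] and Rubin [Ru] confirm much of it when $F(E_{\rm tors})/K$ is abelian. Under that hypothesis, Burungale and Flach [BF] proved the complete formula in analytic rank zero, using the main conjecture of Johnson-Leung and Kings. A converse theorem for CM curves over $\mathbb Q$ is due to Burungale and Tian [BT], and the formula for all curves over $\mathbb Q$ of Selmer corank at most one is announced in [OAI]. Over a general number field, the elliptic units and Shimura varieties used in such results are not available.

In this article we remove the hypothesis on $F$. The proof has four steps.

1. We evaluate the cocycle on local Galois cohomology classes at $p$, by means of Fargues's spaces of divisors [Fa]. The result is integral for every $p$.
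2. We compute its derivatives in tamely ramified directions at the trivial character of any field $L\supset K$.
3. For $L/F$ abelian, this derivative is a polynomial with two factorizations over the characters of $\mathrm{Gal}(L/F)$, one analytic and one arithmetic. Unique factorization identifies the factors.
4. A density theorem carries this identification from characters of finite order to the character of $E$.

Our cocycle is a dual form of the equivariant coherent class of [KS1]. The local cocycles away from $p$ are those of Spiess [Sp]. Step 2 is an analogue of Colmez's residue formula [Co1] and of Gross's refined class number formula [G2]. The choice of auxiliary primes follows Mazur and Rubin [MR], in the language of Sweeting's ultraprimes [Sw]. Elliptic units enter only for the field $K$ itself, to remove one ambiguity in step 3.

### 1.1. Main results

Write $\Omega(E/F)$ for the period and $c_v$ for the Tamagawa numbers of $E/F$.

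**Theorem** (Theorem 6.2). *Let $F$ be any number field and $E/F$ an elliptic curve with complex multiplication over $\overline F$. The following are equivalent:*

1. *$L(E/F,1)\neq0$;*
2. *$\mathrm{Sel}_{p^\infty}(E/F)$ is finite for some prime $p$;*
3. *$E(F)$ and $Ш(E/F)$ are finite.*

*When they hold,*
$$\frac{L(E/F,1)}{\Omega(E/F)}=\frac{|Ш(E/F)|\,\prod_v c_v}{|E(F)|^2}.$$
*If $\mathrm{End}_F(E)=\mathcal O_K$, Gross's refinement of this formula [G1] holds as well.*

For the second result, let $p$ be any prime and $\kappa$ a character of $G_F$ of finite order. Let $X$ be the space of characters of the $\mathbb Z_p^2$-extension of $K$ if $p$ splits, and the Schneider–Teitelbaum curve inside it otherwise. The cocycle defines a $p$-adic $L$-function $\theta$ on $\kappa X$, and a Selmer complex defines a determinant $\theta^{\rm alg}$.

**Theorem** (Theorem 6.1). *We have $\theta=u\,\theta^{\rm alg}$, where $u$ is an analytic function on $\kappa X$ with $|u|=1$ everywhere.*

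We use Kufner's proof of Deligne's conjecture for Hecke characters [Ku] only at the end, to pass from an equality of ideals to an equality of rational numbers.

### 1.2. Outline of the paper

Section 2 constructs $\theta$ and proves its interpolation formula. Section 3 proves the density theorem. Section 4 introduces the tame derivatives and computes them at the trivial character. Section 5 carries out the factorization. Section 6 deduces the two main results.

## 2. The Eisenstein–Kronecker cocycle

We first define local test vectors and prove a reciprocity law for them. We then construct the cocycle and express the Hecke $L$-values through it.

### 2.1. Notation

Fix embeddings $\overline{\mathbb Q}\subset\mathbb C$ and $\overline{\mathbb Q}\subset\mathbb C_p$, and let $\mathfrak p$ be the induced prime of $K$. Let $n=[F:K]$ and $\Sigma=\mathrm{Hom}_K(F,\overline{\mathbb Q})$. Let $\Sigma_v\subset\Sigma$ consist of the embeddings inducing the finite place $v$, and put $d_v=|\Sigma_v|$. Thus $d_v=[F_v:K_{\mathfrak p}]$ if $v\mid\mathfrak p$, and $d_v=0$ otherwise.

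Let $\mathcal O$ be the ring of integers of a finite extension $\mathcal K/K_{\mathfrak p}$, enlarged when necessary. A *coefficient ring* is a finite product of complete Noetherian local $\mathcal O$-algebras with finite residue fields. We make constructions over finite coefficient rings and pass to the limit. Characters of $G_F$ are viewed as idele class characters, with uniformizers corresponding to arithmetic Frobenius elements.

Fix $E_0/\overline{\mathbb Q}$ and a differential $\omega$ with $E_0(\mathbb C)=\mathbb C/\Omega\mathcal O_K$. Choose a complete discrete valuation ring $W\supset\mathcal O$ in $\mathbb C_p$, with residue field $\overline{\mathbb F}_p$, over which $E_0$ has good reduction. We take $\omega$ to be a generator over $W$. Let $e\in T_{\mathfrak p}E_0$ be the generator given by $\Omega$, and let $\xi=\int_e\omega\in B_{\rm dR}$.

The letter $S$ denotes a finite set of finite places. It contains those above $p$, those where our characters ramify, and a distinguished place $v_0\nmid p$. The letter $T$ denotes a nonempty finite set of primes outside $S$ such that the group $U_S$ of $S$-units congruent to $1$ modulo $T$ is torsion-free. Let $\mathrm{Cl}_{S,T}$ be the corresponding ray class group.

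A character $\chi:G_F\to\mathcal O^\times$ has *weight* $k\ge1$ if $\chi(x)=\prod_{\sigma\in\Sigma}\sigma(x)^{-k}$ for $x$ near $1$ in $(F\otimes\mathbb Q_p)^\times$. It then comes from an algebraic Hecke character, and we put
$$L_{S,T}(\chi)=\prod_{\mathfrak c\in T}(\chi(\mathfrak c)-N\mathfrak c)\cdot L_S(\chi^{-1},0).$$
This is nonzero for $k\geq3$.

Let $y\in H^1_f(F_v,\chi)$ and $\sigma\in\Sigma_v$. Extend $\sigma$ to $\overline F$ and write the Bloch–Kato logarithm of $\sigma y$ as $\lambda_\sigma(y)\xi^{-k}$, with $\lambda_\sigma(y)\in\mathbb C_p$. A different extension multiplies $\lambda_\sigma$ by a value of $\chi$. For an $n$-tuple $y$ in $\bigoplus_{v\mid\mathfrak p}H^1_f(F_v,\chi)$, put $\lambda(y)=\det(\lambda_\sigma(y_i))$.

### 2.2. The spaces of test vectors

Let $\chi:F_v^\times\to R^\times$ be continuous. We write $M(\chi)$ for $M\otimes_{\mathcal O}R$ with the action twisted by $\chi$. Cohomology of $F_v^\times$ means cohomology of the abstract group.

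Suppose first that $d_v=0$. Put $\mathcal T_v=C_c^\infty(F_v,W)$, and let $\mathrm{ev}$ be evaluation at $0$. For a locally constant function $f$ on $F_v^\times$, define the cocycle $[f](g)=(1-g)(f\cdot1_{\mathcal O_v})$. Put $t_v=[\chi]$; it takes values in $C^\infty_c(F_v^\times)(\chi)$. The following facts in $H^1(F_v^\times,\mathcal T_v(\chi))$ are immediate.

- If $\chi$ is unramified, then $t_v=(1-\chi(v)^{-1})t_v^{\rm ur}$. Here $t_v^{\rm ur}$ vanishes on units and sends a uniformizer to $1_{\mathcal O_v}$.
- If $f$ is a continuous $1$-cocycle for $\chi$, then $[f]$ takes values in $\mathcal T_v(\chi)$ and $\mathrm{ev}[f]=f$.
- If $\chi=1+\varepsilon f$ with $f$ a cocycle, then $t_v=\varepsilon[f]$. If $\chi=1$, then $[\mathrm{ord}]=t_v^{\rm ur}$.

Now suppose that $d=d_v>0$. The $p$-divisible group $G=E_0[\mathfrak p^\infty]\otimes_{\mathcal O_{\mathfrak p}}\mathcal O_v$ is connected of dimension $d$. Its universal cover is $\mathrm{Spf}\,B$, where $B=W[[X_1^{1/p^\infty},\dots,X_d^{1/p^\infty}]]$, and $F_v^\times$ acts on it [SW, §3.1]. Put
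$$\mathcal T_v=\varprojlim_N H^d_{(X)}(B/p^N).$$
Restriction to the zero section gives an equivariant morphism $\mathrm{ev}:\mathcal T_v\to W[d]$ in the derived category.

Let $G^*$ be the perfectoid space obtained by removing the origin from the special fibre of the universal cover. We use the following facts from [Fa] and [FS, §§II.1–II.3].

- The space $G^*$ parametrizes nonzero sections of $\mathcal O(d)$ on the Fargues–Fontaine curve of $F_v$. The quotient $G^*/F_v^\times$ is the space $\mathrm{Div}^d$ of divisors of degree $d$.
- We have $\mathrm{Div}^1=\mathrm{Spa}\,\mathbb C_p^\flat/W_{F_v}$. Its $F_v^\times$-torsor is the Lubin–Tate torsor.
- The sum map $\pi:(\mathrm{Div}^1)^d\to\mathrm{Div}^d$ is proper, quasi-pro-étale and surjective. It identifies $\mathrm{Div}^d$ with the quotient by $S_d$.

Thus $\chi$ defines a local system on $\mathrm{Div}^d$ whose pullback is $\chi^{\boxtimes d}$. Over a strictly totally disconnected base, $\pi$ is the base change of a map of profinite sets which is a quotient by $S_d$. Hence, for torsion local systems and for the structure sheaf of an untilt, $\pi_*$ has no higher derived functors and $(\pi_*\pi^*\mathcal F)^{S_d}=\mathcal F$. Summing over $S_d$ gives a trace with
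$$\pi^*\mathrm{Tr}=\sum_{g\in S_d}g^*,\qquad \mathrm{Tr}\,\pi^*=d!.$$

For $y_1,\dots,y_d\in H^1(F_v,\chi)$, let $\alpha(y)$ be the image of $\mathrm{Tr}(y_1\boxtimes\dots\boxtimes y_d)$ under
$$H^d(\mathrm{Div}^d,\chi)\longrightarrow H^d_{F_v^\times}\big(\mathrm{Spec}(B/p^N)\setminus V(X),\mathscr O(\chi)\big)\longrightarrow H^1(F_v^\times,\mathcal T_v(\chi)).$$
The first arrow comes from $\mathbb Z/p^N\to W_N(\mathscr O_{G^*})$, and the second is the boundary map of local cohomology. We have identified the coherent cohomology of the punctured adic and Zariski spectra. These agree monomial by monomial on the standard cover of the blow-up of the origin. The map $\alpha$ is multilinear and antisymmetric, and it commutes with change of coefficient ring.

**Proposition 2.1.** *Let $R=\mathcal O[[s]]$ and $\chi\equiv1+sa\pmod{s^2}$. Let $\bar y_j\in\mathrm{Hom}(F_v^\times,\mathcal O)$ be the reduction of $y_j$, and put $m=d!\,|\mu(F_v)|$. Modulo any open ideal, $m\alpha(y)=st'$ for a class $t'$ with*
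$$\mathrm{ev}(t')\equiv\pm m\,a\cup\bar y_1\cup\dots\cup\bar y_d\pmod s.$$

*Proof.* Put $x=\mathrm{Tr}(\boxtimes y_j)$ and $w=\bar y_1\cup\dots\cup\bar y_d$. Let $\iota^*$ denote pullback from the cohomology of $F_v^\times$. We have $\pi^*\iota^*w=\bigcup_j\sum_i\mathrm{pr}_i^*\bar y_j$. This differs from $\pi^*\bar x$ by terms containing a factor from $H^2(F_v,\mathcal O/p^N)$, a group killed by $|\mu(F_v)|$. Taking traces gives $m\bar x=m\iota^*w$.

Represent $mx$ by a cocycle $\tilde x$ and lift $mw$ to a cochain $\tilde w$, with $\tilde x\equiv\iota^*\tilde w$ modulo $s$. Then $s^{-1}(d\tilde w,\iota^*\tilde w-\tilde x)$ is a cocycle in the mapping fibre of $\iota^*$. That fibre maps to the cohomology of $\mathcal T_v(\chi)[-d]$, compatibly with $\mathrm{ev}$. Up to sign, the image is the required $t'$, and $\mathrm{ev}(t')$ is the Bockstein $a\cup mw$ modulo $s$. ∎

### 2.3. An explicit reciprocity law

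Let $\chi$ have weight $k$, and put $\chi^{\rm sm}=\chi\prod_{\sigma\in\Sigma_v}\sigma^k$, a smooth character of $F_v^\times$. The logarithm of $G$ gives functions $z_\sigma$, for $\sigma\in\Sigma_v$, on the generic fibre of the universal cover. Their common zero locus is $F_ve$.

Let $\delta$ be the local cohomology class along $F_v^\times e$ given at $xe$ by the generalized fraction $\chi^{\rm sm}(x)/\prod_\sigma z_\sigma^k$. It is invariant for the action twisted by $\chi$. Its restriction to a compact open subset of $F_v^\times$ is a finite sum of generalized fractions at torsion points. So $[\delta](g)=(1-g)(\delta\cdot1_{\mathcal O_v})$ is a cocycle with values in $\mathcal T_v\widehat\otimes\,\mathbb C_p(\chi)$.

**Proposition 2.2.** *There is $x_0\in F_v^\times$, independent of $\chi$, with the following property. For $y_j\in H^1_f(F_v,\chi)$,*
$$\alpha(y)=\pm\chi(x_0)^{-1}\det(\lambda_\sigma(y_j))\,[\delta]$$
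*after extending scalars to $\mathbb C_p$ and pulling back to any finitely generated abelian group.*

*Proof.* We first work over $\mathbb C_p$, and then pass to the special fibre.

*Classes of degree one.* Put $Y=\mathrm{Spa}\,\mathbb C_p^\flat$. Then $Y_{\mathbb C_p}=Y\times\mathrm{Spd}\,\mathbb C_p$ is the base change to $\mathbb C_p$ of the usual cover of the Fargues–Fontaine curve. The element $e$ is a $Y$-point of the universal cover of $E_0[\mathfrak p^\infty]$, and its logarithm is the function $\xi$ on $Y_{\mathbb C_p}$. The zeros of $\xi$ are the $W_{K_{\mathfrak p}}$-translates of the diagonal point. They lie over $d$ points $x_\sigma$ of $\mathrm{Div}^1_{\mathbb C_p}$.

The chosen extension of $\sigma$, which we may take in the Weil group, gives a point $\infty_\sigma$ above $x_\sigma$. There $e$ specializes to $b_\sigma e$ with $b_\sigma\in K_{\mathfrak p}^\times$. Let $\gamma_\sigma\in H^1_{x_\sigma}(\mathrm{Div}^1_{\mathbb C_p},\mathscr O(\chi))$ be the class of the invariant polar part that equals $(b_\sigma/\xi)^k$ at $\infty_\sigma$.

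A class $y\in H^1_f=H^1_e$ is the coboundary of an element of $B_{\rm cris}^{\varphi=1}\otimes\chi$. This element is a meromorphic function on $Y_{\mathbb C_p}$, and its polar parts are the Bloch–Kato logarithms of the conjugates of $y$ [BK, §3]. Hence $y$ maps to $\pm\sum_\sigma\lambda_\sigma(y)\gamma_\sigma$. By antisymmetry,
$$\mathrm{Tr}(\boxtimes y_j)=\pm\det(\lambda_\sigma(y_j))\,\mathrm{Tr}(\boxtimes\gamma_\sigma).$$

*The product.* Let $\mathsf m:Y^d\to G^*$ be the product of the Lubin–Tate sections on the $d$ factors. The $F_v$-isocrystal of $G$ is the base change of the $K_{\mathfrak p}$-isocrystal of $E_0[\mathfrak p^\infty]$. Its norm to $K_{\mathfrak p}$ is therefore the $d$-th tensor power of the latter. Comparing divisors gives $\mathrm{Nm}(\mathsf m)=b\,e_1\cdots e_d$, where $e_j$ is $e$ on the $j$-th factor. Here $b\in K_{\mathfrak p}^\times$ is the constant comparing two identifications of rank one isocrystals. It follows that
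$$\prod_\sigma z_\sigma\circ\mathsf m=b\,\xi_1\cdots\xi_d.$$

At the point $(\infty_\sigma)_\sigma$ we have $\mathsf m=x_0e$, with $N_{F_v/K_{\mathfrak p}}(x_0)=b\prod b_\sigma$. Near this point, $z_\sigma\circ\mathsf m$ is a unit times the copy of $\xi$ on the $\sigma$-th factor. So $\pi^*\delta$ is given there by
$$\chi^{\rm sm}(x_0)\,b^{-k}\prod_j\xi_j^{-k}=\chi(x_0)\prod_\sigma(b_\sigma/\xi)^k.$$
The support of $\pi^*\delta$ consists of the $d!$ permutations of $(x_\sigma)$. Since $\pi^*$ is injective, $\delta=\pm\chi(x_0)\mathrm{Tr}(\boxtimes\gamma_\sigma)$.

*Passage to the special fibre.* Extend $B$ to $\mathcal O_{\mathbb C_p}$, and let $\mathfrak G$ be $\mathrm{Spa}\,B$ with its closed point removed. Let $\mathfrak G_\eta$ be its generic fibre and $\partial=\{p=0\}$ the complement. The monomial computation used above shows that $B\to R\Gamma(\mathfrak G,\mathscr O)$ is an isomorphism after inverting $p$. Thus
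$$R\Gamma_c(\mathfrak G_\eta,\mathscr O)=\mathrm{fib}\big(B\to R\Gamma(\partial,\mathscr O)\big)[1/p].$$
Reduction modulo $p^N$ gives an equivariant map from this complex to $\mathcal T_v\widehat\otimes\,\mathbb C_p[-d]$. It preserves generalized fractions at torsion points, because their supports miss $\partial$. Inverting $p$ commutes with the cohomology of a finitely generated abelian group.

The class $\mathrm{Tr}(\boxtimes y_j)$ is defined on $\mathfrak G\setminus\{X=0\}$. By construction, $\alpha(y)$ is the image of its boundary in $R\Gamma_c(\mathfrak G_\eta,\mathscr O)[1]$. By excision, this boundary depends only on the restriction to $\mathfrak G_\eta\setminus\{0\}$, so we may compute it with $\delta$. The class $\delta\cdot1_{F_v\setminus\mathcal O_v}$ extends to all of $\mathfrak G_\eta$ and agrees with $\delta$ near $\partial$. The boundary is its failure to be invariant, which is $\pm[\delta]$. ∎

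### 2.4. The smoothed cocycle

For a fractional ideal $\mathfrak a$ prime to $S\cup T$, put $A_{\mathfrak a}=E_0\otimes_{\mathcal O_K}\mathfrak a$, so that $A_{\mathfrak a}(\mathbb C)=\mathbb C^\Sigma/\Omega\mathfrak a$. Over $W/p^N$, form $\mathcal A=\varprojlim A_{\mathfrak{am}}$, where $\mathfrak m$ runs over the ideals supported in $S$. The group $U_S$ acts on $\mathcal A$.

Choose a generator of $\mathfrak c^{-1}/\mathcal O_F$ for each $\mathfrak c\in T$. Their partial sums give $U_S$-fixed sections $x_J$, for $J\subset T$, with $x_\emptyset=0$. Let $D$ be their union and $\mathcal I_D$ its ideal.

Multiplication by $p^N$ kills $H^i(A_{\mathfrak a},\mathscr O/p^N)$ for $i>0$, so $R\Gamma(\mathcal A,\mathscr O)=W/p^N$. The degree zero cycle $\sum_J(-1)^{|T\setminus J|}[x_J]$ therefore defines a map $R\Gamma(\mathcal A,\mathcal I_D)\to W/p^N[-1]$.

The cohomology of $\mathscr O$ with supports in the $S$-power torsion is $\mathcal T/p^N[-n]$, where $\mathcal T=\bigotimes_{v\in S}\mathcal T_v$. Define $\mathcal T^\circ$ by replacing the factor at $v_0$ with $C_c^\infty(F_{v_0}^\times,W)$. Its supports miss $D$. Forgetting supports gives the $U_S$-equivariant *Eisenstein–Kronecker cocycle*
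$$\mathrm{Eis}_{\mathfrak a}:\mathcal T^\circ\longrightarrow W/p^N[n-1].$$

The group $U_S$ has rank $n-1+|S|$. For a tuple $t$ of local classes of degree one, with $t_{v_0}$ at $v_0$, put
$$Z_S(t)=\sum_{\mathfrak a\in\mathrm{Cl}_{S,T}}\chi(\mathfrak a)\;\mathrm{Eis}_{\mathfrak a}\Big(\bigcup_{v\in S}t\Big)\cap[U_S].$$
With compatible orientations, for $v\notin S\cup T$ we have
$$Z_{S\cup\{v\}}(t,t_v^{\rm ur})=Z_S(t).\tag{2.1}$$
Indeed, let $h$ be the order of $v$ in $\mathrm{Cl}_{S,T}$. The group $U_{S\cup\{v\}}/U_S$ is generated by an element of valuation $h$. On it, $t_v^{\rm ur}$ takes the value $\sum_{i<h}\chi(v)^i1_{v^i\mathcal O_v}$, so (2.1) is Shapiro's lemma.

Let $y$ consist of $d_v$ classes in $H^1(F_v,\chi)$ for each $v\mid\mathfrak p$. We define
$$\theta(\chi;y)=Z_S\big((\alpha(y_v))_{v\mid\mathfrak p},\ (t_v)_{v\nmid\mathfrak p}\big)\in R\,\widehat\otimes_{\mathcal O}W.$$

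### 2.5. Parametrization of the Hecke $L$-values

**Theorem 2.3.** *If $\chi$ has weight $k\ge1$ and $y$ consists of classes in $H^1_f$, then*
$$\theta(\chi;y)=\pm\chi(g)\,\Omega^{-nk}\lambda(y)\,L_{S,T}(\chi).$$
*The element $g\in\prod_{v\mid\mathfrak p}F_v^\times$ is independent of $\chi$, $S$ and $T$. The sign depends only on the orientations and on the parity of $k$.*

*Proof.* By Proposition 2.2 we may replace each $\alpha(y_v)$ with $[\delta]$. Shapiro's lemma then reduces $U_S$ to $U_\emptyset$ and replaces $\mathrm{Cl}_{S,T}$ with the ray class group modulo $T$.

We must evaluate the cocycle on the class $\delta_\phi=\sum_x\phi(x)/\prod_\sigma(z_\sigma-\Omega\sigma x)^k$ on some $A=A_{\mathfrak{am}}$. Here $\phi$ is the smooth part of $\chi$, restricted to $\prod_{v\in S}\mathcal O_v^\times$ and viewed as a function on $\mathfrak a/\mathfrak{am}$.

Choose $p^j\equiv1$ modulo $T$. Multiplication by $p^j$ fixes $D$ and acts by $p^{ji}$ on $H^i(A,\mathscr O)$. After inverting $p$, the passage from $A$ to $\mathcal A$ is therefore the projection of $H^n_{U_\emptyset}(A,\mathcal I_D)$ onto the eigenspace of eigenvalue $1$. This description is algebraic, so we may compute over $\mathbb C$. We use a Gaussian transgression, as in [BCG] and [KS1].

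On $\mathbb C^\Sigma\times\mathbb R_{>0}^\Sigma$ consider the $(\bar\partial+d_r)$-closed form
$$\Xi=\bigwedge_{\sigma}\frac{(r_\sigma\bar z_\sigma)^{k-1}}{(k-1)!}\,e^{-r_\sigma|z_\sigma|^2}\,d(r_\sigma\bar z_\sigma).$$
Let $\Xi_\phi$ be the sum of its translates by $\Omega\mathfrak a$, weighted by $\phi$. Write $r=\tau r'$ with $\prod r'_\sigma=1$. Equivariant Dolbeault cohomology is computed on $(A(\mathbb C)\times\{r'\})/U_\emptyset$.

The pair $(\Xi_\phi|_\tau,\ \int_\tau^\infty\Xi_\phi|_D)$ is a cocycle for $\mathcal I_D$ whose class is independent of $\tau$. As $\tau\to\infty$, the form $\Xi$ tends to the current $\pm\bigwedge\bar\partial(z_\sigma^{-k})$. So this class is $\pm\delta_\phi$.

As $\tau\to0$, Poisson summation shows that $\Xi_\phi|_D$ decays exponentially and that $\Xi_\phi|_\tau$ tends to a constant multiple of $\bigwedge d\bar z_\sigma$. This constant form has eigenvalue $p^{jn}$, so the projection removes it. The contribution of $x_J$ is therefore
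$$\int_{\mathbb R_{>0}^\Sigma/U_\emptyset}\Xi_\phi|_{x_J}=\pm\,\Omega^{-nk}\sum_{w\in(x_J+\mathfrak a)/U_\emptyset}\frac{\phi(w)}{N_{F/K}(w)^k\,|N_{F/K}(w)|^{2s}}\bigg|_{s=0}.$$
Here $x_J$ is represented by an element that is $0$ modulo $\mathfrak m$ at $S$. The equality follows by inserting $\prod r_\sigma^s$, unfolding for $\mathrm{Re}\,s\gg0$, and continuing analytically.

Summing over $J$ and $\mathfrak a$ gives an Euler product. Its factor at $\mathfrak c\in T$ is
$$\chi(\mathfrak c)-\frac{N\mathfrak c-1}{1-\chi(\mathfrak c)^{-1}}=\frac{\chi(\mathfrak c)-N\mathfrak c}{1-\chi(\mathfrak c)^{-1}},$$
so the product is $L_{S,T}(\chi)$. ∎

## 3. $p$-adic properties of the local conditions

In this section we put the spaces $H^1_f$ into an analytic family. We then show that polynomial identities on this family can be checked at characters of finite order.

### 3.1. The character variety

Let $K_\infty/K$ be the $\mathbb Z_p^2$-extension and $\Gamma$ its Galois group. Put $\Lambda=\mathcal O[[\Gamma]]$ and $\Lambda_W=W[[\Gamma]]$, and let $\widehat\Gamma$ be the open bidisc of characters.

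Let $a:\Gamma\to p^2\mathcal O$ be a nonzero multiple of the logarithm of a weight one character of $G_K$, and put $\chi_s=\exp(sa)$. The homomorphism $a$ is nonzero on every decomposition group, and it is not a multiple of the cyclotomic logarithm. The characters $\chi_s$ of even weight $k\geq4$ accumulate at $s=0$.

If $p$ splits, put $X=\widehat\Gamma$. Otherwise, let $X\subset\widehat\Gamma$ be the smooth curve of characters whose derivative on inertia is $K_{\mathfrak p}$-linear. Over $\mathbb C_p$ it is the image of an open disc, namely the character variety of an $\mathcal O_{\mathfrak p}$-lattice containing $\Gamma$ [ST]. In both cases $X$ is connected and contains the $\chi_s$ and all characters of finite order. Every character of $G_F$ of weight $k$ lies in $\kappa X$ for some $\kappa$ of finite order.

Let $v\mid\mathfrak p$ and $\chi\in\kappa X$. If $p$ splits, put $\ell_v(\chi)=H^1(F_v,\chi)$. Otherwise, $\chi\otimes_{\mathbb Q_p}\mathbb C_p$ is the sum of two parts, according as the two actions of $K_{\mathfrak p}$ agree or are conjugate. The Sen operator vanishes on the conjugate part. Let $\ell_v(\chi)$ be the kernel of the map from $H^1(F_v,\chi)$ to the $H^1$ of that part.

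**Lemma 3.1.**

1. *In weight $k\geq1$, we have $\ell_v(\chi)=H^1_f(F_v,\chi)$, of dimension $d_v$.*
2. *The space $\ell_v(1)\subset\mathrm{Hom}(F_v^\times,\mathcal K)$ is spanned by $\mathrm{ord}$ and the $\log\circ\,\sigma$ for $\sigma\in\Sigma_v$. For $\kappa$ of finite order with $\kappa_v\ne1$, the space $\ell_v(\kappa)$ has dimension $d_v$.*
3. *Near each of these points, the cocycles with class in $\ell_v$ form an analytic vector bundle of rank $d_v+1$.*

*Proof.* At these points $H^2(F_v,\chi)=0$, so the cocycles form a bundle of rank $[F_v:\mathbb Q_p]+1$. This settles (3) in the split case, where (1) and (2) are standard.

In the nonsplit case, the map defining $\ell_v$ has a target of dimension $d_v$. It is surjective at the points considered. In weight $k$, it is dual to an injective Bloch–Kato exponential, and it kills $H^1_e=H^1_f$. For $\kappa$, restrict to a field where $\kappa$ is trivial; the map then takes the conjugate derivatives of a homomorphism.

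Finally, this map is the off-diagonal entry of the Sen operator of the extension defined by a cocycle. It is therefore analytic in $\chi$ [BC, §4.1], which gives (3). ∎

We define $\ell(\rho\chi)\subset H^1(K_{\mathfrak p},\rho\chi)$ in the same way for any Artin representation $\rho$ of $G_{K_{\mathfrak p}}$. This is compatible with Shapiro's lemma.

### 3.2. A density theorem

A *polynomial* on $H^1(K_{\mathfrak p},\rho\otimes\Lambda)$ is a polynomial, with coefficients in $\Lambda_W$, in the Tate pairings with finitely many fixed classes. Every multilinear form becomes a polynomial after multiplication by a nonzero element of $\Lambda$.

**Theorem 3.2.** *Let $\chi'\in X$. Suppose that a polynomial $P$ vanishes on $\ell(\rho\chi'\eta)$ for all $\eta\in\widehat\Gamma$ of finite order outside a proper Zariski closed subset. Then $P$ vanishes on $\ell(\rho\chi)$ for all $\chi$ outside a proper analytic subset of $X$. If $P$ is linear, then $P=0$.*

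*Proof.* The split case is clear, so let $p$ be nonsplit. After multiplying $P$ by an element of $\Lambda_W$, we may assume that it vanishes for all $\eta$.

The field $M=\mathbb Q_{p^2}(\mu_{p^3})$ contains every quadratic extension of $\mathbb Q_p$. Corestriction is surjective on $\ell$, so we may work over $M$. We assume $M\subset\mathcal K$, and put $\Gamma_1=1+p^3\mathbb Z_p=\mathrm{Gal}(M(\mu_{p^\infty})/M)$.

Let $\mathbf D$ be the cyclotomic $(\varphi,\Gamma_1)$-module of $\rho\otimes\Lambda$. Its Iwasawa cohomology is $\mathbf D^{\psi=1}$. Let $\mathcal O_{\mathcal E}(\Gamma_1)$ be the $p$-adic completion of $\mathcal O[[\Gamma_1]][1/(\gamma-1)]$, where $\gamma$ is a generator, and let $\mathcal E^\dagger(\Gamma_1)$ be the corresponding field of bounded overconvergent series. We use two facts from [CC] and [Co3, §V.1].

(a) The map $1-\varphi$ induces an isomorphism $\mathcal O_{\mathcal E}(\Gamma_1)\widehat\otimes\,\mathbf D^{\psi=1}\cong\mathbf D^{\psi=0}$. Applied to the finite quotients of $\Lambda$, this gives an isomorphism of finite free $\mathcal O_{\mathcal E}(\Gamma_1)[[\Gamma]]$-modules compatible with specialization.

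(b) For each specialization $\mathbf D_\chi$, it induces an isomorphism $\mathcal E^\dagger(\Gamma_1)\otimes\mathbf D_\chi^{\psi=1}\cong\mathbf D_\chi^{\dagger,\psi=0}$. For small $r$, the module $\mathbf D_\chi^{(0,r],\psi=0}$ is stable under the bounded series converging on a suitable annulus.

By (a), $P$ gives a polynomial on $\mathbf D^{\psi=0}$, after the finite extension of scalars from $\Gamma_1$ to the cyclotomic quotient of $\Gamma$. By (b), an element of $\mathbf D_\chi^{\dagger,\psi=0}$ can be specialized to $H^1(M,\rho\chi\eta)$ for every character $\eta$ of $\Gamma_1$ of large conductor.

There is a $\Gamma_1$-stable decomposition into summands of equal rank,
$$\mathbf D^{\psi=0}=\bigoplus_{i,b}\mathbf D_{i,b}.$$
Here $b\in(\mathbb Z/p^3)^\times$, the index $i$ is an embedding of $\mathbb Q_{p^2}$ into $\mathcal K$, and $\mathbf D_{i,b}$ is the $i$-part of $[\epsilon]^b\varphi^3(\mathbf D)$, with $\epsilon=(\zeta_{p^m})_m$.

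Let $\chi\in X$, and let $\eta$ have large conductor $p^m$. The space $\rho\chi\eta\otimes\mathbb C_p$ has components indexed by $\tau\in\mathrm{Gal}(M/\mathbb Q_p)$. Fix a $\tau$ that is nontrivial on $K_{\mathfrak p}$, so that the Sen operator vanishes on its component.

For $y\in\mathbf D_\chi^{\psi=1}$, the image of its specialization in the $H^1$ of this component is the class of $\iota_m(y)$ in the $\eta$-twisted coinvariants of the Sen module [CC, §IV]. Here $\iota_m$ is the usual localization map. The element $\iota_m(\varphi y)=\iota_{m-1}(y)$ has smaller level, so we may replace $y$ by $(1-\varphi)y$. By (b), the same formula then holds on all of $\mathbf D_\chi^{\dagger,\psi=0}$.

On $\mathbf D_{i,b}$ we have $\iota_m([\epsilon]^b\varphi^3x)=\zeta_{p^m}^b\iota_{m-3}(x)$. The group $1+p^{m-3}\mathbb Z_p$ acts on the $\tau$-component of this element through $g\mapsto\zeta_{p^m}^{b(g-1)}$. Moreover, $\iota_m$ is $\varphi^{-m}$-semilinear over $\mathbb Q_{p^2}$. So the $\tau$-component kills all summands but one. The surviving pair $(i,b)$ is obtained from $\tau$ by a bijection that depends only on the parity of $m$ and on $\eta(1+p^{m-3})$.

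Fix these two data. Let $\mathbf D'$ be the sum of the summands that are not attached to any $\tau$ nontrivial on $K_{\mathfrak p}$. It has half the rank of $\mathbf D^{\psi=0}$, and it is independent of $\chi$. For each $\chi\in X$ and almost all $\eta$ with the given data, an overconvergent basis of $\mathbf D'_\chi$ specializes to a basis of a half-dimensional subspace of $\ell(\rho\chi\eta)$.

Take $\chi\in\chi'\widehat\Gamma_{\rm tors}$. The coefficients of $P$ on this basis are bounded overconvergent series over a discretely valued field, with infinitely many zeros approaching the boundary. Hence they vanish. These $\chi$ are Zariski dense, so $P$ vanishes on $\mathbf D'$. If $P$ is linear, then varying the two data shows that it kills every summand, so $P=0$.

Now take $\chi=\chi_s$ with $s\in\mathbb Z_p$. Outside a countable set of $s$, every $\ell(\rho\chi_s\eta)$ is half-dimensional, by Lemma 3.1. So $P$ vanishes on it for almost all $\eta$ with the given data. A single $\eta$ then works for uncountably many $s$. These points accumulate on the connected curve $X$, and the theorem follows. ∎

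## 4. Tame derivatives

We now differentiate $\theta$ in tamely ramified directions and define the corresponding Selmer determinants. We then compute both at the trivial character.

### 4.1. Ultraprimes

Fix a nonprincipal ultrafilter on the positive integers $N$. All limits in $N$ are taken along it, as in [Sw]. The limit of modules with a bounded number of generators is the completion of their ultraproduct. Exact sequences and Poitou–Tate duality for finite coefficients pass to this limit. We replace $W$ by the completion of its ultrapower, which is again a complete discrete valuation ring. The proof of Theorem 3.2 applies unchanged.

Let $L/F$ be finite Galois. Put $L_N=LK_N(\mu_{p^N})$, where $K_N$ is the fixed field of $\Gamma^{p^N}$, and let $L_\infty=\bigcup L_N$. By Sah's lemma,
$$H^1(L_N/F,\mu_{p^N})\ \text{ and }\ H^1(L_N/L,\mu_{p^N})\ \text{ have bounded exponent.}\tag{4.1}$$

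An *$L$-admissible ultraprime* $\mathfrak q$ is a sequence of primes $\mathfrak q_N$ of $F$ that split completely in $L_N$. Let $\mathbf H$ be the ultraproduct of the groups $G_{L_N}$. By Chebotarev's theorem, every element of $\mathbf H$ is the Frobenius of such an ultraprime in any prescribed sequence of finite quotients.

The module $\mathrm{Hom}(F_{\mathfrak q_N}^\times,\mathcal O/p^N)$ has a basis $\mathrm{ord},\log$. We normalize $\log$ on units by the Kummer pairing with Frobenius.

Let $Q$ be a set of $r$ admissible ultraprimes, and choose $c_{\mathfrak q}\in\mathcal O\,\mathrm{ord}\oplus\mathcal O\log$ for each $\mathfrak q\in Q$. For $\chi$ factoring through $\mathrm{Gal}(L_\infty/F)$, put
$$\theta(\chi;y,c)=\lim_N Z_{S\cup Q_N}\big((\alpha(y_v)),(t_v),([c_{\mathfrak q}])\big).$$
This is linear in each $c_{\mathfrak q}$. By (2.1), setting $c_{\mathfrak q}=\mathrm{ord}$ removes $\mathfrak q$.

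### 4.2. Selmer determinants

Over a finite coefficient ring $R$, and for large $N$, let $C$ be the mapping fibre of
$$R\Gamma(G_{F,S\cup T\cup Q_N},\chi)\oplus R^{Q}\longrightarrow\bigoplus_{v\in S\cup Q_N}R\Gamma(F_v,\chi),$$
where $R^Q$ maps to the groups $H^0(F_{\mathfrak q},\chi)$. Since $S$ and $T$ are nonempty, $C$ is represented by a two-term free complex $P^1\to P^2$. By the Euler characteristic formula, $\operatorname{rank}P^2-\operatorname{rank}P^1=n+r$. The ranks can be taken bounded, so we may pass to the limit.

Classes $y_1,\dots,y_n\in\bigoplus_{v\mid p}H^1(F_v,\chi)$ and the $c_{\mathfrak q}$ map to $H^2(C)$. Lifting them to $P^2$, we define
$$\theta^{\rm alg}(\chi;y,c)=\det\big(P^1\oplus R^{n+r}\to P^2\big).$$
This multilinear form is well defined up to a unit and commutes with base change. Up to units, the usual local triangles give the following rules.

- Adding $v$ to $S$ multiplies $\theta^{\rm alg}$ by $1-\chi(v)^{-1}$.
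- Adding $\mathfrak c$ to $T$ multiplies it by $\chi(\mathfrak c)-N\mathfrak c$.
- Setting $c_{\mathfrak q}=\mathrm{ord}$ removes $\mathfrak q$.
- Suppose that $v\in S\setminus\{v_0\}$ and $\chi_v=1+\varepsilon f$ for a cocycle $f$. Then $\theta^{\rm alg}$ is $\varepsilon$ times the determinant obtained by adding, at $v$, the local condition $[R\xrightarrow{\varepsilon}R]$ that maps to $1$ and $f$.

**Lemma 4.1.** *Let $L/F$ be abelian. Let $\chi$ take values in the integers of a local field of any characteristic. Assume that $\chi_v\ne1$ for $v\in S$, that $\chi(\mathfrak c)\neq N\mathfrak c$ for $\mathfrak c\in T$, and that the $y_i$ are linearly independent. Then $\theta^{\rm alg}(\chi;y,c)\ne0$ for some $Q$ and $c$.*

*Proof.* Work over the local field. The determinant vanishes exactly when a Selmer group is nonzero. Its classes lie in $\langle y\rangle$ at $p$, vanish at the other places of $S$, and lie in $\langle c_{\mathfrak q}\rangle$ at each $\mathfrak q$. The dual Selmer group has the same dimension.

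Suppose that $x$ and $x^*$ are nonzero classes in these two groups. The characters $\chi$ and $\chi^{-1}(1)$ are nontrivial, and $L_\infty/F$ is abelian. By Sah's lemma, $x$ and $x^*$ therefore restrict to nonzero homomorphisms on $\mathbf H$. A group is not the union of two proper subgroups, so both are nonzero at some admissible ultraprime $\mathfrak r$.

Add $\mathfrak r$ with $c_{\mathfrak r}=\log$. Reciprocity against $x^*$ shows that every class in the new Selmer group vanishes at $\mathfrak r$. So the dimension drops, and we conclude by induction. ∎

### 4.3. Derivatives as leading terms

**Lemma 4.2.** *Let $\chi:\mathrm{Gal}(L_\infty/F)\to\mathcal O^\times$ and $g\in G_{F(\mu_{p^\infty})}$ satisfy $\chi(g)\ne1$. Fix $Q$, $c$, and a finite set of places containing $S\cup T$. There is a constant $m$ such that, for every large $N$, there exist:*

- *a set $S'_N$ of at most $m$ new primes, with Frobenius $g$ in $L_N$;*
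- *a homomorphism $b_N:G_F\to\mathcal O/p^N$ that is unramified outside $Q_N\cup S'_N$, trivial at the given places, and equal to $p^mc_{\mathfrak q}$ at each $\mathfrak q_N$.*

*Put $\tilde\chi=\chi\exp(p^2\varepsilon b_N)$ and $\nu_N=p^{(m+2)r}\prod_{v\in S'_N}(1-\chi(v)^{-1})$. Then $\nu_N$ has bounded valuation, and*
$$\theta_{S\cup Q_N\cup S'_N}(\tilde\chi;y)\equiv\varepsilon^r\nu_N\,\theta(\chi;y,c)\pmod{\varepsilon^{r+1}}$$
*modulo a power of $p$ that tends to infinity with $N$. The same holds for $\theta^{\rm alg}$, up to a unit independent of $y$.*

*Proof.* Let $\mathcal Z\subset H^1(F,\mu_{p^N})$ be the group of classes unramified outside the given places and $Q_N$. It has a bounded number of generators. A class vanishing at every element of $gG_{L_N}$ vanishes on $G_{L_N}$, so it has bounded order by (4.1).

We can therefore choose boundedly many primes with Frobenius in $gG_{L_N}$ such that localization at them has kernel on $\mathcal Z$ killed by a fixed $p^m$. Poitou–Tate duality now gives $b_N$.

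At $\mathfrak q_N$ we have $\tilde\chi=1+\varepsilon f$ with $f\equiv p^{m+2}c_{\mathfrak q}$ modulo $\varepsilon$. The congruences follow from §2.2, from (2.1), and from the rules of §4.2. ∎

### 4.4. The refined class number formula

For each $v\mid\mathfrak p$, let $y_v$ consist of $d_v$ cocycles for $\chi_s$ over $\mathcal O[[s]]$. Consider the homomorphisms
$$a_v\ \ (v\in S\setminus\{v_0\}),\qquad \bar y_{v,j}\ \ (v\mid\mathfrak p),\qquad c_{\mathfrak q}\ \ (\mathfrak q\in Q).$$
Their number is the rank of $U_{S\cup Q_N}$. Let $\mathrm{Reg}(c)$ be the limit of their determinant on a basis of this group. Let $h\neq0$ be the limit of $|\mathrm{Cl}_{S\cup Q_N,T}|$.

**Theorem 4.3.** *Modulo $s^{|S|}$, both $\theta(\chi_s;y,c)$ and $\theta^{\rm alg}(\chi_s;y,c)$ equal $s^{|S|-1}h\,\mathrm{Reg}(c)$, up to units.*

*Proof.* By §2.2 and Proposition 2.1, each local class at $v\in S\setminus\{v_0\}$ is divisible by $s$. The constants in Proposition 2.1 cancel in the limit. It remains to evaluate $Z$ at the trivial character.

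Write $\mathcal T/\mathcal T^\circ=\mathcal T'$ for the tensor product over the places other than $v_0$. The triangle $\mathcal T^\circ\to\mathcal T\to\mathcal T'$, shifted by $-n$, maps to
$$R\Gamma(\mathcal A,\mathcal I_D)\to R\Gamma(\mathcal A,\mathscr O)\to R\Gamma(D,\mathscr O).$$
The last vertical map is $\bigotimes\mathrm{ev}$ on the zero section, and it is zero on the other sections. So $\mathrm{Eis}_{\mathfrak a}$, composed with the boundary map, is $\pm\bigotimes\mathrm{ev}$.

The class $t_{v_0}$ is the boundary of $\pm1$. Each ideal class therefore contributes the cup product of the listed homomorphisms evaluated on the fundamental class, which is $\pm\mathrm{Reg}(c)$.

For $\theta^{\rm alg}$, apply the last rule of §4.2 at each $v\in S\setminus\{v_0\}$. Modulo $s$, what remains is the complex for the trivial character with local condition $H^0$ at all places of $S\cup Q_N$ except $v_0$. By Poitou–Tate duality and Kummer theory, its only cohomology is an extension of $\mathrm{Hom}(U_{S\cup Q_N},\mathcal O)$ by the dual of the $p$-part of $\mathrm{Cl}_{S\cup Q_N,T}$. The local classes map to the listed homomorphisms, which gives the formula. ∎

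### 4.5. Regulator polynomials

Put $G=\mathrm{Gal}(L/F)$, and pull $S$, $Q$ and $c$ back to $L$. Let $\mathcal U$ be $\mathcal K$ tensored with the limit of the groups of $S\cup Q_N$-units of $L$. Put
$$\mathcal H_c=\Big(\bigoplus_{w\mid\mathfrak p}\ell_w(1)\ \oplus\bigoplus_{w\in S,\ w\nmid\mathfrak p}\mathcal K\,\mathrm{ord}_w\ \oplus\bigoplus_{\mathfrak q}\mathcal Kc_{\mathfrak q}\Big)\Big/\mathcal Ka.$$
Evaluation gives a $G$-equivariant pairing $\mathcal H_c\times\mathcal U\to\mathcal K$. The $G$-modules $\mathcal H_c$ and $\mathcal U^\vee$ are isomorphic, by Dirichlet's unit theorem.

For a representation $\rho$ of $G$, let $\Delta_\rho(c)$ be the determinant of the pairing between $(\mathcal H_c\otimes\rho)^G$ and $(\mathcal U\otimes\rho^\vee)^G$. Up to nonzero constants, $\Delta_\rho$ is independent of $S$ and $L$, multiplicative in $\rho$, and invariant under induction. For a linear character $\kappa$, it is linear in each $c_{\mathfrak q}$.

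We write $\propto$ for equality up to a nonzero constant. By Lemma 3.1(3), after rescaling $s$, we may choose $y$ in Theorem 4.3 for the field $L$ so that $y$ spans $\ell$ for small $s\neq0$, and so that $a_w$ and the $\bar y_{w,j}$ span $\ell_w(1)$. For this choice, if $G$ is abelian,
$$\mathrm{Reg}_L(c)\propto\prod_{\kappa\in\widehat G}\Delta_\kappa(c).\tag{4.2}$$

Call $Q$ *good* for $L$ if the $\Delta_\kappa$, for the linear characters $\kappa$ of $G$, are absolutely irreducible and pairwise non-proportional.

**Lemma 4.4.** *Every finite set of $L$-admissible ultraprimes is contained in a good one.*

*Proof.* By class field theory, a nonzero vector in the kernel of the pairing on the side of $\mathcal H_c$ extends to a global homomorphism $x$. Its restriction to $\mathbf H$ is nonzero. Otherwise $x$ would factor through $\Gamma$, and the local conditions at $p$ would force $x\in\mathcal Ka$. A nonzero kernel vector in $\mathcal U$ gives a Kummer homomorphism $x^*$ on $\mathbf H$, which is nonzero by (4.1).

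Conjugation acts on $x$ and on $x^*$ through characters, of finite and infinite order respectively. Distinct $\kappa$ give distinct characters. So the homomorphisms $x,x^*,x',x'^*$ attached to $\kappa\ne\kappa'$ are linearly independent. The image of $\mathbf H$ under linearly independent homomorphisms is Zariski dense, since we are in characteristic zero. We can therefore meet finitely many nontrivial polynomial inequalities in their values with a single $g\in\mathbf H$.

Adding an ultraprime $\mathfrak r$ with Frobenius $g$ borders the matrix of $\Delta_\kappa$ by one row and one column. We normalize so that $\Delta_\kappa(c,\mathrm{ord})=\Delta_\kappa(c)$. For $c_{\mathfrak r}=\log$, the new row and column pair with the kernel vectors to give nonzero multiples of $x^*(g)$ and $x(g)$. For $x(g)$ this is the reciprocity law.

Thus the corank drops whenever $x(g)x^*(g)\ne0$. At a point $c$ of corank one,
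$$\Delta_\kappa(c,\log)=\beta\,x(g)x^*(g),\tag{4.3}$$
with $\beta\neq0$ independent of $g$.

We may now enlarge $Q$ so that it is nonempty and all $\Delta_\kappa$ are nonzero at some point $c^0$. For each $\kappa$ and $\mathfrak q\in Q$, changing the $\mathfrak q$-coordinate of $c^0$ gives a zero $c^1$ of $\Delta_\kappa$, of corank one. Choose $g$ so that (4.3) is nonzero at all these points. If $\Delta_\kappa\propto\Delta_{\kappa'}$ with $\kappa\neq\kappa'$, normalize them to be equal, and require also that the two values (4.3) differ at a common point $c^1$.

The new polynomials are pairwise non-proportional. Suppose that one of them factors. Its factors involve disjoint sets of variables, so some factor involves a prime $\mathfrak q$ but not $\mathfrak r$. Setting $c_{\mathfrak r}=\mathrm{ord}$ shows that this factor vanishes at $c^1$. This contradicts (4.3). ∎

## 5. Factorization of the tame derivatives

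In this section we show that, at characters of finite order, the tame derivatives of $\theta$ are multiples of the regulator polynomials.

### 5.1. Artin formalism

Let $\kappa$ have finite order, and let $y$ be an analytic basis of $\ell(\kappa\chi_s)$ for small $s\ne0$. By Theorem 2.3, $\theta(\kappa\chi_s;y)$ is not identically zero. Put
$$q_F(\kappa;c)=\frac{\theta(\kappa\chi_s;y,c)}{\theta(\kappa\chi_s;y)}.$$
This is a Laurent series in $s$, independent of $y$, whose coefficients are multilinear in $c$. It equals $1$ when every $c_{\mathfrak q}=\mathrm{ord}$. Let $\bar q_F(\kappa;c)$ be its leading coefficient.

**Proposition 5.1.** *Let $F\subset F_i\subset L$, and let $\kappa_i$ be characters of $\mathrm{Gal}(L/F_i)$ with $\sum_in_i\,\mathrm{Ind}_{F_i}^F\kappa_i=0$. For every set $Q$ of $L$-admissible ultraprimes of $F$,*
$$\prod_iq_{F_i}(\kappa_i;c)^{n_i}=1.$$
*Each factor may be formed with its own $S$, $T$ and $v_0$. In particular, $q_F$ does not depend on these choices.*

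*Proof.* It suffices to check the cross-multiplied identity at the points $\chi_s$ of weight at least $3$. Apply Lemma 4.2 with $g\in G_{L(\mu_{p^\infty})}$ and with $b_N$ trivial below all the sets $S$ and $T$. Let $G_N$ be the image of $b_N$, and let $\eta\in\widehat G_N$.

Twisting by $\eta$ does not change the local components at $S\cup T$. By Theorem 2.3, the ratio
$$\theta_{F_i,\,S\cup Q_N\cup S'_N}(\kappa_i\chi_s\eta;y)\big/\theta_{F_i,S}(\kappa_i\chi_s;y)$$
is therefore a ratio of Hecke $L$-values in which the factors at $S$ and $T$ cancel. The product of the $n_i$-th powers of these ratios is $1$, by the Artin formalism.

After cross-multiplication, this is an identity in $W[G_N]$. Specialize it along $\exp(p^2\varepsilon b_N)$ and compare leading terms in $\varepsilon$. The factors $\nu_N$ have bounded valuation and cancel. Letting $N\to\infty$ proves the proposition. ∎

### 5.2. Matching the factors

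**Proposition 5.2.** *There is $\mathbf a\in\widehat{\mathbb Z}^\times$, independent of $F$, such that*
$$\bar q_F(\kappa;c)\propto\Delta_{\kappa^{\mathbf a}}(c)$$
*for every $F/K$, every $\kappa$ of finite order, and every $Q$ that is good for the field cut out by $\kappa$.*

*Proof.* Let $L/F$ be abelian with group $G$, and let $Q$ be good for $L$. Proposition 5.1, Theorem 4.3 and (4.2) give
$$\prod_{\kappa\in\widehat G}\bar q_F(\kappa;c)\propto\prod_{\kappa\in\widehat G}\Delta_\kappa(c).$$
All factors are linear in each $c_{\mathfrak q}$, and those on the right are irreducible. By unique factorization, $\bar q_F(\kappa;c)\propto\Delta_{\Psi_F(\kappa)}(c)$ for a permutation $\Psi_F$ of $\widehat G$.

Any two good sets lie in a third, and setting the extra variables equal to $\mathrm{ord}$ preserves this relation. So $\Psi_F$ depends on neither $Q$ nor $L$. It is a permutation of all characters of finite order that preserves each finite subgroup. In particular, $\Psi_F(\kappa)$ is a power of $\kappa$.

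Let $L/F$ again be abelian, and let $\kappa$ be any character of $G_F$ of finite order. Choose $\kappa'\in\langle\kappa\rangle$ with $\kappa'|_L=\Psi_L(\kappa|_L)$. Apply Proposition 5.1 to $\mathrm{Ind}\,\kappa|_L=\sum_{\eta\in\widehat G}\kappa\eta$, with $Q$ good for the compositum of $L$ and the field of $\kappa$. To compute $\bar q_L$, enlarge the pullback of $Q$ to a good set and specialize; the specialization $\prod_\eta\Delta_{\kappa'\eta}$ is nonzero. We obtain
$$\prod_\eta\Delta_{\kappa'\eta}\propto\prod_\eta\Delta_{\Psi_F(\kappa\eta)}.$$
Hence $\Psi_F(\kappa\eta)|_L=\Psi_L(\kappa|_L)$ for all $\eta\in\widehat G$. Taking $G$ cyclic shows that $\Psi_F(\kappa\eta)\in\Psi_F(\kappa)\langle\eta\rangle$ for all $\kappa$ and $\eta$.

If $\langle\kappa\rangle\cap\langle\eta\rangle=1$ and $\Psi_F(\kappa\eta)=(\kappa\eta)^j$, it follows that $\Psi_F(\kappa)=\kappa^j$ and $\Psi_F(\eta)=\eta^j$. There are characters $\eta$ of any order independent of two given ones. So $\Psi_F(\kappa)=\kappa^{\mathbf a_F}$ for a single $\mathbf a_F\in\widehat{\mathbb Z}^\times$. Moreover, $\mathbf a_L=\mathbf a_F$ when $L/F$ is abelian.

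Finally, let $L/F$ be Galois. By Artin's induction theorem, $m\cdot1=\sum_Cn_C\,\mathrm{Ind}_C^G1$ for some $m>0$, the sum being over cyclic subgroups. We have $\mathbf a_{L^C}=\mathbf a_L$ for each $C$.

By Theorems 2.3 and 3.2, there are characters $\eta$ of $G_F$, of order divisible by any given integer, that satisfy two conditions over $F$ and over all the $L^C$: their local components at $S$ are nontrivial, and $\theta(\eta;y)\neq0$. For such $\eta$, each series $q$ is regular at $s=0$, and its value there equals $1$ at $c=\mathrm{ord}$. It therefore stays nonzero when the variables are pulled back from $F$. Proposition 5.1 gives
$$\Delta_{\eta^{\mathbf a_F}}^m\propto\prod_C\Delta_{\mathrm{Ind}_C\,\eta^{\mathbf a_L}}^{n_C}\propto\Delta_{\eta^{\mathbf a_L}}^m.$$
So $\mathbf a_F=\mathbf a_L$. Taking $L$ Galois over $K$ shows that $\mathbf a_F=\mathbf a_K$. ∎

If $\kappa_v\neq1$ for all $v\in S$, and $y$ spans $\ell(\kappa)$, then
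$$\theta^{\rm alg}(\kappa;y,c)\propto\Delta_\kappa(c).\tag{5.1}$$
Indeed, both sides vanish exactly when the Selmer group of Lemma 4.1 is nonzero. For good $Q$ they are multilinear with the same irreducible zero locus. The general case follows by specialization.

### 5.3. The field $K$

**Proposition 5.3.** *We have $\mathbf a=1$.*

*Proof.* Take $F=K$ and $T=\{\mathfrak c\}$. Let $S$ contain the conductor of a fixed character $\chi'$ of weight one. Let $z$ be the $\mathfrak c$-smoothed norm-compatible system of elliptic units for $S$. It is a global Iwasawa cohomology class for $\mathbb Z_p(1)$, unramified outside $p$.

We use Kato's form of Wiles's reciprocity law [Ka, Proposition 15.9]. It says that, for every twist $\chi$ of $\chi'$ by a character of finite order unramified outside $S$, and for $y\in H^1_f(K_{\mathfrak p},\chi)$,
$$\langle z,y\rangle=\text{const}\cdot\lambda(y)L_{S,T}(\chi).$$
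The constant is nonzero and independent of the twist and of $S$. By Theorem 2.3 and the linear case of Theorem 3.2, we get
$$\langle z,y\rangle=\pm\,\text{const}\cdot\chi(g)^{-1}\theta(\chi;y)\tag{5.2}$$
for the universal character and all $y\in H^1(K_{\mathfrak p},\chi)$. When $p$ splits, the same holds at $\bar{\mathfrak p}$, with the cocycle attached to that prime.

As in the previous proof, choose $\kappa$ of order divisible by a given integer, with nontrivial local components at $S$ and with $\theta(\kappa;y)\ne0$ for $y$ spanning $\ell(\kappa)$. We may assume that $\kappa$ is nontrivial on $G_{K(\mu_{p^\infty})}$. Complete $y$ to a basis $y,y'$ of $\bigoplus_{v\mid p}H^1(K_v,\kappa)$.

Take $b_N$ and $G_N$ as before. For $\eta\in\widehat G_N$, consider the linear form $\theta^{\rm alg}(\kappa\eta;\cdot)$ for the set $S\cup Q_N\cup S'_N$. If it is nonzero, its kernel consists of localizations of global classes that vanish at the other places of this set. These pair to zero with $z$. So in all cases
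$$\langle z,y\rangle\,\theta^{\rm alg}(y')=\langle z,y'\rangle\,\theta^{\rm alg}(y),$$
and this identity holds in $\mathcal O[G_N]$.

Specialize it along $\exp(p^2\varepsilon b_N)$. By (5.2) and Lemma 4.2, all four factors are divisible by $\varepsilon^r$, up to a bounded power of $p$. Comparing the coefficients of $\varepsilon^{2r}$ shows that
$$\theta^{\rm alg}(\kappa;y,c)=0\quad\Longrightarrow\quad\theta(\kappa;y,c)\,\theta^{\rm alg}(\kappa;y',c)=0.$$

By Lemma 4.1, no nonzero combination of $y$ and $y'$ makes $\theta^{\rm alg}$ vanish for all $Q$ and $c$. So, for a large good $Q$, the polynomial $\theta^{\rm alg}(\kappa;y',c)$ is not a multiple of the irreducible polynomial (5.1). Hence $\Delta_\kappa$ divides $\theta(\kappa;y,c)\propto\Delta_{\kappa^{\mathbf a}}$, and $\kappa^{\mathbf a}=\kappa$. ∎

**Theorem 5.4.** *Let $\kappa$ have finite order and cut out $L$, and let $Q$ be $L$-admissible. For $\chi\in\kappa X$ outside a proper analytic subset, and $y$ in $\ell(\chi)$,*
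$$\theta(\chi;y,c)\,\theta^{\rm alg}(\chi;y,\mathrm{ord})=\theta^{\rm alg}(\chi;y,c)\,\theta(\chi;y).$$

*Proof.* Let $\chi\in\kappa X$ have finite order and nontrivial local components at $S$. Then $Q$ is admissible for the field of $\chi$, and we may enlarge it to a good set. The value $\theta(\chi;y,c)$ is either zero or a multiple of $\bar q_F(\chi;c)$. By Propositions 5.2 and 5.3 and by (5.1), both $\theta(\chi;y,c)$ and $\theta^{\rm alg}(\chi;y,c)$ are multiples of $\Delta_\chi(c)$. So the identity holds at $\chi$.

Now apply Theorem 3.2 to the difference of the two sides, with $\rho=\bigoplus_{v\mid\mathfrak p}(\mathrm{Ind}_{F_v}^{K_{\mathfrak p}}\kappa_v)^{d_v}$. ∎

## 6. The main conjecture and the Birch and Swinnerton-Dyer formula

We first prove the main conjecture, and then specialize it at the character of $E$.

### 6.1. The main conjecture

**Theorem 6.1.** *Let $F/K$ be finite, $p$ any prime, and $\kappa$ a character of $G_F$ of finite order. There is an analytic function $u$ on $\kappa X$, with $|u|=1$ everywhere, such that*
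$$\theta(\chi;y)=u(\chi)\,\theta^{\rm alg}(\chi;y)$$
*for every local analytic basis $y$ of $\ell$.*

*Proof.* The function $\theta(\chi;y)$ is not identically zero. By Lemma 4.1 and Theorem 5.4, neither is $\theta^{\rm alg}(\chi;y)$. So $u=\theta/\theta^{\rm alg}$ is a meromorphic function on $\kappa X$.

By Theorem 2.3 and §4.2, $u$ is independent of $S$, $T$ and $v_0$, up to $\Lambda^\times$. By Theorem 5.4, for every admissible $Q$,
$$\theta(\chi;y,c)=u(\chi)\,\theta^{\rm alg}(\chi;y,c)\quad\text{up to }\Lambda^\times.\tag{6.1}$$

*Integrality.* The ring $\Lambda_W$ embeds into the field $\mathcal M$ of meromorphic functions on $\kappa X$. Let $\mathfrak P$ be a height one prime of $\Lambda_W$. Let $\mathcal V\subset\mathrm{Spec}\,\Lambda$ be the open set on which

- $\chi_v\ne1$ for $v\in S$;
- $\chi_v$ is not the cyclotomic character for $v\mid\mathfrak p$;
- $\chi(\mathfrak c)\ne N\mathfrak c$ for $\mathfrak c\in T$.

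Take $S$ to consist of $v_0$, the places above $p$, and the ramified places of $\kappa$. The conditions above $p$ fail only in codimension two, because the decomposition groups there are open in $\Gamma$. At another ramified place, failure forces both $p=0$ and $\chi(v)=1$, which again has codimension two. By Chebotarev's theorem, we can choose $v_0$ and $T$ so that $\mathfrak P$ lies over $\mathcal V$.

Over $\mathcal V$, the modules $H^1(F_v,\chi)$ for $v\mid\mathfrak p$ are locally free and commute with base change. Let $\mathrm{Gr}\to\mathcal V$ be the product of their Grassmannians of $d_v$-planes. The forms $\theta^{\rm alg}(\cdot,c)$ are sections of the Plücker line bundle.

Since $\mathcal V$ omits the closed point, the closed points of $\mathrm{Gr}$ have local fields as residue fields. By Lemma 4.1, the sections $\theta^{\rm alg}(\cdot,c)$ have no common zero as $Q$ and $c$ vary.

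Now $\ell$ is an $\mathcal M$-point of $\mathrm{Gr}$. By properness, it extends to every valuation ring of $\mathcal M$ containing $(\Lambda_W)_{\mathfrak P}$. In such a ring, for a primitive $y$, some $\theta^{\rm alg}(y,c)$ is a unit, while $\theta(y,c)$ is integral. By (6.1), $u$ lies in that ring.

Thus $u$ is integral over $(\Lambda_W)_{\mathfrak P}$ for every $\mathfrak P$. Since $\Lambda_W$ is normal, $u$ is integral over $\Lambda_W$. In particular, $u$ is analytic and $|u|\le1$.

*The absolute value.* Let $L$ be the field cut out by $\kappa$, with group $G$. Let $u_L$ be the function attached to $L$ and its trivial character. At a point $\chi=\chi_s$ of weight at least $3$, we claim that
$$|u_L(\chi)|=\prod_{\eta\in\widehat G}|u_F(\eta\chi)|.\tag{6.2}$$

Choose $y_1,\dots,y_n$ in $\bigoplus_{w\mid\mathfrak p}H^1_f(L_w,\chi)$ forming a $\mathcal K[G]$-basis. Let $y^\eta$ be their images in the cohomology of $\eta\chi$. Evaluate both determinants for $L$ on the basis $(gy_i)_{g\in G,\,i}$, with $S$ and $T$ pulled back from $F$.

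The complex $C$ for $L$ is the complex for $F$ with coefficients $\chi\otimes\mathcal O[G]$. So $\theta^{\rm alg}_L$ is a unit times $\prod_\eta\theta^{\rm alg}_F(\eta\chi;y^\eta)$. The group determinant formula gives $|\lambda((gy_i))|=\prod_\eta|\lambda(y^\eta)|$. Theorem 2.3 and the Artin formalism then give the same factorization for $|\theta_L|$. This proves (6.2).

Choose $Q$ and $c$ with $\mathrm{Reg}_L(c)\ne0$, using Lemma 4.4. Then (6.1) and Theorem 4.3 give $|u_L(1)|=1$. Letting $s\to0$ in (6.2), we obtain $\prod_\eta|u_F(\eta)|=1$. Each factor is at most $1$, so $|u_F(\kappa)|=1$.

An analytic function on an open polydisc that is bounded by $1$, and has absolute value $1$ at one point, has absolute value $1$ everywhere. This applies to $u$ by §3.1. ∎

### 6.2. The Birch and Swinnerton-Dyer formula

**Theorem 6.2.** *Let $E$ be an elliptic curve over a number field $F$, with complex multiplication over $\overline F$. Then $L(E/F,1)\ne0$ if and only if $\mathrm{Sel}_{p^\infty}(E/F)$ is finite for one prime $p$, or equivalently for all $p$. In that case $E(F)$ and $Ш(E/F)$ are finite, and the Birch and Swinnerton-Dyer formula holds. If $\mathrm{End}_F(E)=\mathcal O_K$, so does Gross's refinement, in the form of [BF, Theorem 1.1].*

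*Proof.* Suppose first that the complex multiplication is defined over $F$. By isogeny invariance we may assume that $\mathrm{End}_F(E)=\mathcal O_K$. Let $\psi_E$ be the Hecke character of $E$.

The character $\chi$ on $T_{\mathfrak p}E$ has weight one. We have $L(\chi^{-1},0)=L(\bar\psi_E,1)$ and $L(E/F,1)=|L(\bar\psi_E,1)|^2$. Write $E(F_v)_{\mathfrak p}$ for the $\mathfrak p$-adic completion of $E(F_v)$. Let $y$ consist of the Kummer classes of $d_v$ independent points of $E(F_v)_{\mathfrak p}$, for each $v\mid\mathfrak p$.

By Theorem 2.3, $\theta(\chi;y)\neq0$ if and only if $L(E/F,1)\ne0$. By the definition of $C$, we have $\theta^{\rm alg}(\chi;y)\neq0$ if and only if the $\mathfrak p^\infty$-Selmer group of $E$ is finite. Theorem 6.1 thus proves the equivalence. Assume from now on that $L(E/F,1)\ne0$.

Choose a differential $\omega_E$ over $F$, and use it to identify $\mathrm{Lie}\,E$ with $F$. Choose a basis $e_1,\dots,e_n$ of the Lie algebra of the Néron model over $\mathcal O_K\otimes\mathbb Z_{(p)}$. Let $\Omega_\sigma$ be the period of $\omega_E^\sigma$ on a generator of $H_1(E^\sigma(\mathbb C),\mathbb Z_{(p)})$. Then
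$$\Omega_E=\prod_\sigma\Omega_\sigma\big/\det(\sigma e_i)$$
is Gross's period, normalized at $p$.

Put $\|x\|=|x|^{-[K_{\mathfrak p}:\mathbb Q_p]}$, so that $\|x\|=|\mathcal O_{\mathfrak p}/x|$ for nonzero $x\in\mathcal O_{\mathfrak p}$. Let $I$ be the generalized index of the span of the $\log y_i$ in the $\mathfrak p$-adic completion of the Néron Lie algebra.

Choose isogenies $E^\sigma\to E_0$ of degree prime to $p$, and write the pullback of $\omega$ as $\beta_\sigma\omega_E^\sigma$. Up to $p$-adic units, $\Omega=\beta_\sigma\Omega_\sigma$ and $\lambda_\sigma=\beta_\sigma\,\sigma\circ\log_{\omega_E}$ [BK, Example 3.10.1]. Theorem 2.3 therefore gives
$$\|\theta(\chi;y)\|=I\cdot\|L_{S,T}(\chi)/\Omega_E\|.$$

Consider next the Selmer complex with local conditions $E(F_v)_{\mathfrak p}$ at $v\in S$. Its cohomology groups in degrees $1$, $2$ and $3$ are $E(F)[\mathfrak p^\infty]$, $Ш(E/F)[\mathfrak p^\infty]$ and the dual of $E(F)[\bar{\mathfrak p}^\infty]$ [BF, Lemma 1]. Comparing it with the complex defining $\theta^{\rm alg}$ gives
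$$\|\theta^{\rm alg}(\chi;y)\|=\prod_{\mathfrak c\in T}\|\chi(\mathfrak c)-N\mathfrak c\|\cdot\prod_{v\in S}[E(F_v)_{\mathfrak p}:\langle y_v\rangle]\cdot\frac{|Ш(E/F)[\mathfrak p^\infty]|}{|E(F)[\mathfrak p^\infty]|\,|E(F)[\bar{\mathfrak p}^\infty]|}.$$

Let $\Phi_v$ be the group of rational components of the Néron model at $v$. Let $P_v$ be $1-\psi_E(v)^{-1}$ at a place of good reduction, and $1$ otherwise. The local volume formula [BF, Lemma 3] reads
$$\prod_{v\in S}[E(F_v)_{\mathfrak p}:\langle y_v\rangle]=I\cdot\prod_{v\in S}|\Phi_v[\mathfrak p^\infty]|\,\|P_v\|.$$

By Theorem 6.1, $\|\theta\|=\|\theta^{\rm alg}\|$. Cancelling $I$, the $P_v$ and the smoothing factors, we obtain
$$\Big\|\frac{L(\bar\psi_E,1)}{\Omega_E}\Big\|=\frac{|Ш(E/F)[\mathfrak p^\infty]|\,\prod_v|\Phi_v[\mathfrak p^\infty]|}{|E(F)[\mathfrak p^\infty]|\,|E(F)[\bar{\mathfrak p}^\infty]|}.\tag{6.3}$$

Deligne's conjecture for $\psi_E$, proved in [Ku], says that $L(\bar\psi_E,1)/\Omega_E\in K$. Formula (6.3) holds for every prime $\mathfrak p$ of $K$, and its left side is $1$ for almost all $\mathfrak p$. So $Ш(E/F)$ is finite, and (6.3) is Gross's formula. Taking norms to $\mathbb Q$ gives the Birch and Swinnerton-Dyer formula, as in [BF, Corollary 1].

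Now suppose that the complex multiplication is not defined over $F$. Then $\mathrm{Res}_{FK/F}E$ is isogenous to $E\times E$. The equivalences and the finiteness statements descend from $FK$ to $F$. The Birch and Swinnerton-Dyer quotient is invariant under restriction of scalars and under isogeny [Mi], so its square for $E/F$ is $1$.

Finally, $L(E/F,s)$ is the $L$-function of a dihedral cuspidal representation of $\mathrm{PGL}_2$ over $F$. Its central value is nonnegative [LR], so the quotient is $1$. ∎
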